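\documentclass{article}

\usepackage[english]{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}[section]
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lemma}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{conj}[teor]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{remark}[teor]{Remark}

\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\F{\mathcal F}
\def\dbar{\overline\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Bounding the orbit space of a holomorphic correspondence: Ahlfors finiteness and an area inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The regular set $\Omega$ of a holomorphic correspondence $\F$ on a compact Riemann surface is the analogue of the ordinary set of a Kleinian group. We prove that Ahlfors' finiteness theorem holds for every correspondence: the space of grand orbits in $\Omega$ has finitely many components, and each is a compact Riemann surface with finitely many punctures and finitely many marked points. We also bound its hyperbolic area in terms of the critical values of $\F$. The bound reduces to Bers' area inequality for Kleinian groups. It is attained by Schottky groups, by generic hyperbolic rational maps, and in the modular mating family. We end with a conjecture on the best bound in terms of the bidegree alone.
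\end{abstract}

\section{Introduction}\label{intro}

A {\it holomorphic correspondence} on a compact Riemann surface $Z$ is a multivalued map
$$\F=p_2\circ p_1^{-1},\qquad p_1,p_2:X\to Z,$$
where $X$ is a second compact Riemann surface and $p_1,p_2$ are non-constant on each of its components. Rational maps are correspondences, and so are finitely generated Kleinian groups: one takes for $X$ the disjoint union of the graphs of the generators. Fatou proposed studying the two subjects together in this setting (see the survey \cite{LM}). The foundations of a general theory were laid by Bullett and Penrose \cite{BP2}, who defined the {\it regular set} $\Omega$ of $\F$ and its space of grand orbits $S=\Omega/\langle\F\rangle$.

For Kleinian groups the basic result on $S$ is Ahlfors' finiteness theorem \cite{A}. Its counterpart for rational maps is Sullivan's theorem on wandering domains \cite{S}, together with the description of the orbit space in \cite{MS}. To our knowledge it has remained open whether there is such a theorem for correspondences in general. In the families studied so far, for instance in \cite{BP1,Bu,BL,BLLM,LLM}, the orbit space is known because a fundamental domain or a mating is part of the construction.

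Here we prove the finiteness theorem for every correspondence, with no hypothesis on degree, genus, reducibility or critical orbits. We mark the points of $S$ over which the projection $\Omega\to S$ is branched, and show that $S$ is a finite union of compact surfaces with finitely many punctures and finitely many marked points. Unless $Z\setminus\Omega$ is finite, $S$ is a hyperbolic orbifold, and
\begin{equation}\label{main_ineq}
\Area(S)\le 2\pi A(\F),\qquad A(\F):=2r-\chi(Z)+\sum_{w\in V}\Big(1-\frac1{e(w)}\Big)
\end{equation}
(Theorem \ref{main}). In this formula $r$ is the number of components of $X$ of genus zero, $V$ is the set of critical values of $p_1$ and $p_2$, and $e(w)$ is the largest local degree of $p_1$ or $p_2$ over $w$. For a group with $N$ generators (\ref{main_ineq}) is Bers' inequality $\Area(S)\le4\pi(N-1)$ \cite{Be}.

An instructive example appears in the work of Bullett, Lomonaco, Lobato do Nascimento, Suarez Navarro and Ratis Laude \cite{BLNSR} on the modular mating family $\F_a$. There $S$ is the modular surface, which has no moduli. They attach to the parameter $a$ the position of the critical value on this surface, and they prove that it varies analytically by transporting Beltrami forms to the orbit space. Our argument also involves Beltrami forms on the orbit space. Whatever can move on $S$, whether its conformal structure or a marked critical value, must move the correspondence, and a correspondence has only finitely many directions in which to move. Their family also displays the main obstacle. A modular surface with no critical value on it cannot be moved at all, so quasiconformal deformation alone cannot rule out infinitely many such components.

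The same obstacle arose for Kleinian groups, and was removed by Greenberg \cite{G} and by Bers \cite{Be}. We follow Bers in replacing vector fields by sections of a high power $T^k$ of the tangent bundle, and we use a cut-off function due to Ahlfors \cite{A}. Related finiteness arguments have been given for maps of finite type \cite{E}, for rational maps in infinitesimal form \cite{As}, and for transversely holomorphic foliations \cite{GGS}. Three things are different for correspondences. Our cocycles have poles at critical points, which may lie on $\partial\Omega$, where the fields in question are not smooth. We do not know in advance that $\partial\Omega$ contains any repelling cycles. Finally, there is no parabolic M\"obius map with which to describe a puncture.

In Section \ref{prelim} we set up the orbit space. In Section \ref{deform} we show that a deformation carried by $S$ has a well-defined jet at each critical value, and we use these jets to count deformations (Proposition \ref{count}). In Section \ref{type} we take $k=1$ and deduce that each component of $S$ has finite type (Theorem \ref{finite_type}). In Section \ref{area} we let $k\to\infty$ and prove the main theorem. It follows that $\Omega$ has no wandering components, and that a Fuchsian group acting on a component of $\Omega$ must be a lattice.

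In Section \ref{sphere} we turn to correspondences of bidegree $(d_1:d_2)$ on the sphere. We prove that $\Area(S)\le2\pi(d_1+d_2-2)$ when the components of $X$ have genus at most one, and also in any genus when $\F$ satisfies no relations. In Section \ref{conjectures} we conjecture that this bound always holds. The Appendix (Section \ref{equality}) exhibits cases of equality in (\ref{main_ineq}).

\section{Preliminaries and notation}\label{prelim}

The regular set and its basic properties go back to \cite{BP2}. We include proofs, since we shall need the precise covering statement in Lemma \ref{covering}.

\subsection{Correspondences and their iterates}

Neither $Z$ nor $X$ is required to be connected. We write $\sim$ for the equivalence relation on $Z$ generated by $p_1(x)\sim p_2(x)$. Its classes are the {\it grand orbits}. We assume that any two components of $Z$ are linked by a chain of components of $X$; otherwise $\F$ splits into finitely many correspondences, which can be treated separately. Every grand orbit then meets every component of $Z$.

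Compose $\F$ and $\F^{-1}$ finitely many times, in any order, by forming fibre products and normalising. An {\it iterate} is a connected component $Y$ of the resulting compact Riemann surface, together with its two non-constant projections $a,b:Y\to Z$. The empty composition is allowed. There are countably many iterates, and $z\sim z'$ if and only if $(z,z')=(a(t),b(t))$ for some iterate and some $t\in Y$. The maps $a$ and $b$ are unbranched at $t$ unless $a(t)$ is equivalent to a point of $V$.

\subsection{Classical tools}

We fix smooth metrics on $Z$ and $X$, and write $T$ and $K$ for the tangent and cotangent bundles of a Riemann surface. Besides the Riemann--Roch theorem we use the following facts (see \cite{Fo} and \cite{A,Kr}).

\begin{enumerate}
\item[(T1)] Let $L$ be a holomorphic line bundle on a compact Riemann surface, and $\mu$ a bounded measurable $(0,1)$-form with values in $L$. The equation $\dbar v=\mu$ is always solvable locally. It is solvable globally if and only if $\int\mu\phi=0$ for all $\phi\in H^0(K\otimes L^{-1})$, a space of dimension $h^1(L)$. Every solution is continuous, with modulus of continuity $O(\delta\log(1/\delta))$.

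\item[(T2)] Let $Q(R)$ be the space of integrable holomorphic quadratic differentials on a connected Riemann surface $R$. If $\dim Q(R)<\infty$ then $R$ has {\it finite type}, that is, $R$ is a compact surface with finitely many points removed.

\item[(T3)] If $W\to R$ is a holomorphic covering of connected hyperbolic surfaces, then push-forward (the Poincar\'e series) maps $Q(W)$ onto $Q(R)$.

\item[(T4)] Holomorphic maps of $\D$ into a connected compact Riemann surface which omit three given points form a normal family. In particular, non-constant maps of $\D$ into $Z$, or into $X$, with pairwise disjoint images form a normal family.
\end{enumerate}

\subsection{The regular set}

\begin{defi}
A point $z\in Z$ is {\it regular} if it has a neighbourhood $U$ such that finitely many iterates account for all pairs of equivalent points in $U$. The set of regular points is denoted by $\Omega$. We call $\F$ {\it elementary} if $Z\setminus\Omega$ is finite.
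\end{defi}

A local branch of an analytic curve which is covered by countably many iterates lies in one of them. So $z$ is regular if and only if the graph of $\sim$ is an analytic curve near $(z,z)$. We assume from now on that $\Omega\ne\emptyset$.

\begin{lemma}\label{local_form}
The set $\Omega$ is open and is a union of grand orbits. At each $z\in\Omega$ there is a centred coordinate $\zeta$, and an integer $m=m(z)\ge1$, such that near $z$ we have $\zeta\sim\zeta'$ if and only if $\zeta^m=\zeta'^m$.
\end{lemma}

\begin{proof}
Openness is clear. Let $u$ be a coordinate centred at $z\in\Omega$. Grand orbits are countable, so near $(0,0)$ the graph of $\sim$ is defined by a Weierstrass polynomial $P(u,u')$ in $u'$, of some degree $m$ and without repeated factors. For small $u\neq0$ the points near $0$ equivalent to $u$ are the $m$ distinct roots of $P(u,\cdot)$. Hence $h(u):=P(u,0)$, which is their product up to sign, is constant on classes. Since $\sim$ is symmetric, $P(u,u')$ and $P(u',u)$ differ by a unit. So $h(u)$ is a unit times $P(0,u)=u^m$, and $h=\zeta^m$ for some coordinate $\zeta$. A class with $m$ points which lies in a fibre of $h$ is the whole fibre.

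Now let $(z,z')=(a(t_0),b(t_0))$ for some iterate. Near $(z',z')$ the graph of $\sim$ is the image of the curve $\{h(a(t))=h(a(t'))\}$ under the finite map $b\times b$. It is therefore analytic, and $z'\in\Omega$.
\end{proof}

Note that if $\F$ is not elementary then the complement of $\Omega$ is infinite in every component of $Z$.

\subsection{The orbit space and its marked points}

Let $\pi:\Omega\to S$ be the projection to the space of grand orbits. The functions $\zeta^m$ provide charts on $S$. They are compatible, because two of them pulled back to an iterate have the same fibres. Thus $\pi$ is holomorphic, with local degree $m(z)$ at $z$.

\begin{lemma}\label{covering}
Let $s\in S$.

(i) The function $m$ is bounded on $\pi^{-1}(s)$.

(ii) There are arbitrarily small coordinate discs $D\cong\D$ centred at $s$ such that $\pi^{-1}(D)$ is the disjoint union of the images of injective holomorphic maps $\beta_z:\D\to\Omega$, one for each $z\in\pi^{-1}(s)$, with $\beta_z(0)=z$ and $\pi(\beta_z(\zeta))=\zeta^{m(z)}$.

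(iii) The space $S$ is Hausdorff.
\end{lemma}

\begin{proof}
(i) From $\pi\circ p_1=\pi\circ p_2$ we see that $m(p_1(x))=m(p_2(x))$ unless $x$ is a critical point of $p_1$ or $p_2$. There are finitely many such $x$, so $m$ takes finitely many values on a grand orbit.

(ii) Take a disc $U$ as in Lemma \ref{local_form}, centred at a point $z_0$ over $s$, so small that no point of $U\setminus\{z_0\}$ is equivalent to a point of $V$. Put $D=\pi(U)$. For any iterate, $a$ is unbranched over $U\setminus\{z_0\}$. So each component of $a^{-1}(U)$ is a disc, with a coordinate $t\in\D$ in which $\pi\circ b=\pi\circ a=t^N$ for some $N$. It follows that $\pi$ is locally injective at $b(t)$ for $t\ne0$.

Suppose $b(t_1)=b(t_2)$ with $t_1\ne t_2$. Then $t_1\neq0$ and $t_2=\omega t_1$, where $\omega^N=1$. Local injectivity of $\pi$ gives $b(\omega t)=b(t)$ near $t_1$, and hence for all $t$. The roots of unity with this property form a group, of order $j$ say. Then $b(t)=\beta(t^j)$ with $\beta$ injective, and $\pi(\beta(\zeta))=\zeta^{N/j}$.

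The images of these maps $\beta$ cover $\pi^{-1}(D)$. If two images meet, they determine the same local inverse of $\pi$ at some point of $D\setminus\{s\}$, and they coincide by analytic continuation.

(iii) Let $z'\in\Omega$ with $\pi(z')\ne s$. By Lemma \ref{local_form} the orbit $\pi^{-1}(s)$ is at a positive distance $\varepsilon$ from $z'$. The $\beta_z$ form a normal family by (T4), and the $m(z)$ are bounded. So if $D'\subset D$ is a small enough disc about $s$, then $\pi^{-1}(D')$ lies within distance $\varepsilon/2$ of $\pi^{-1}(s)$, and misses a neighbourhood of $z'$.
\end{proof}

\begin{defi}
The {\it weight} of $s\in S$ is $\nu(s)=\max\{m(z):\pi(z)=s\}$, and $s$ is {\it marked} if $\nu(s)>1$. We write $S^*$ for the set of unmarked points, and $\Omega^*=\pi^{-1}(S^*)$.
\end{defi}

By Lemma \ref{covering} the marked points form a closed discrete set, and $\pi:\Omega^*\to S^*$ is a covering. For a Kleinian group the marked points are the images of elliptic fixed points. For a rational map they are the images of critical orbits.

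\section{Deforming a correspondence from its orbit space}\label{deform}

\subsection{Invariant fields and test forms}

Fix an integer $k\ge1$. A {\it $k$-field} is a continuous section of $T^k$, and a {\it Beltrami form of weight $k$} is a $(0,1)$-form with values in $T^k$. Away from the critical points of a holomorphic map $p$ they pull back by
$$p^*v=\frac{v\circ p}{(p')^k},\qquad p^*\mu=\frac{(\mu\circ p)\,\overline{p'}}{(p')^k},$$
and pull-back commutes with $\dbar$.

A $k$-field $v$ on $Z$ is {\it invariant} if $p_1^*v=p_2^*v$. Then $a^*v=b^*v$ for every iterate, so on $\Omega^*$ we have $v=\pi^*v_0$ for a $k$-field $v_0$ on $S^*$. In the coordinates of Lemma \ref{covering},
\begin{equation}\label{descent}
v_0(\zeta^m)=(m\zeta^{m-1})^k\,v(\zeta).
\end{equation}
Let $i_k$ be the dimension of the space of invariant {\it holomorphic} $k$-fields.

\begin{lemma}\label{few_invariant}
If $\F$ is not elementary then $i_k\le1$.
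\end{lemma}

\begin{proof}
An invariant field which vanishes on one component of $Z$ vanishes on all of them. So the ratio of two independent invariant holomorphic fields would be a meromorphic function $h$, non-constant on every component, with $h\circ p_1=h\circ p_2$. Every iterate would then lie in the curve $\{h(z)=h(z')\}$. This curve has finitely many irreducible components, so every point would be regular.
\end{proof}

\begin{defi}
A {\it test disc} is a disc $D\subset S^*$, as in Lemma \ref{covering}, which contains no point of $\pi(V\cap\Omega)$. A {\it test form} is a finite sum $\mu$ of smooth Beltrami forms of weight $k$, each compactly supported in a test disc. We write $\hat\mu$ for the form on $Z$ equal to $\pi^*\mu$ on $\Omega$ and to zero elsewhere. We say that $\mu$ is {\it trivial} if $\hat\mu=\dbar v$ for some invariant $k$-field $v$.
\end{defi}

When $k=1$, a test form is an infinitesimal deformation of $S$ with its marked points, and it is trivial when it does not move $\F$. If $\hat\mu=\dbar v$ with $v$ invariant, then $\dbar v_0=\mu$ on $S^*$.

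Test forms are produced as follows. Choose a test disc in a component of $S$, with coordinate $y$, and a smooth bump function $\rho\ge0$, $\rho\not\equiv0$, compactly supported in it. To a $(k+1)$-differential $\phi=\phi(y)\,dy^{k+1}$ which is holomorphic on the disc we associate
\begin{equation}\label{dual_form}
\mu_\phi=\rho\,\overline{\phi(y)}\;d\bar y\otimes\partial_y^{\,k}.
\end{equation}
The map $\phi\mapsto\mu_\phi$ is conjugate-linear, and $\int\mu_\phi\,\phi\ne0$ unless $\phi=0$.

\begin{lemma}\label{bounded}
If $\mu$ is a test form, then $\hat\mu$ is bounded on $Z$, and $p_1^*\hat\mu=p_2^*\hat\mu$ is bounded on $X$.
\end{lemma}

\begin{proof}
We may assume that $\mu$ is supported in a single test disc $D$. Both $\pi$ and $\pi\circ p_1=\pi\circ p_2$ are trivial coverings over $D$. On the image of an inverse branch $\gamma$ of either map, the pull-back of $\mu$ has norm $|\mu|\,\|\gamma'\|^{k-1}$. The branches have disjoint images, so by (T4) their derivatives are uniformly bounded on the support of $\mu$.
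\end{proof}

\subsection{The jet at a critical value}

If a critical value lies on $\partial\Omega$, then the support of $\hat\mu$ may accumulate there. Nevertheless a solution of $\dbar v=\hat\mu$ has a Taylor expansion at that point, up to the order that we need.

\begin{lemma}\label{jet}
Let $\mu$ be a test form, and $v$ a $k$-field on $Z$ with $\dbar v=\hat\mu$. Let $w\in V$, let $e=e(w)$, and let $z$ be a coordinate centred at $w$. There is a unique polynomial $P_w$ of degree less than $k(1-1/e)$ such that
$$v(z)=P_w(z)+O\big(|z|^{k(1-1/e)}\big).$$
It depends linearly on $v$. For $i=1,2$, the field $p_i^*(v-P_w)$ is bounded near every point of $p_i^{-1}(w)$.
\end{lemma}

\begin{proof}
Uniqueness is clear, and linearity follows from it. Choose $i$ and $x\in p_i^{-1}(w)$ so that $p_i(t)=t^e$ in a coordinate centred at $x$. By Lemma \ref{bounded} and (T1) there is a continuous field $u$ near $x$ with $\dbar u=p_i^*\hat\mu$. The difference $p_i^*v-u$ is holomorphic for $t\ne0$, and it is $O(|t|^{-k(e-1)})$ because $v$ is bounded. Multiplying by $(et^{e-1})^k$, we obtain
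$$v(t^e)=g(t)+O\big(|t|^{k(e-1)}\big),$$
where $g$ is a polynomial of degree less than $k(e-1)$. This determines $g$. The left side is unchanged when $t$ is multiplied by an $e$-th root of unity, so $g(t)=P_w(t^e)$ for a polynomial $P_w$, as required.

At a point over $w$ where the local degree is $e'\le e$, the pull-back of $v-P_w$ is $O(|t|^{k(1-e'/e)})$, which is bounded.
\end{proof}

\subsection{Counting deformations}

Put
$$N_k=\sum_{w\in V}\big\lceil k(1-1/e(w))\big\rceil+h^0(X,T^k)-h^0(Z,T^k)+h^1(Z,T^k).$$
Let $r'$ be the number of components of $X$ of genus one. By Riemann--Roch, $h^0(X,T^k)=(2k+1)r+r'$ and $h^0(Z,T^k)-h^1(Z,T^k)=(k+\frac12)\chi(Z)$. Therefore
\begin{equation}\label{Nk}
N_1=\#V+3r+r'-\tfrac32\chi(Z),\qquad N_k=kA(\F)+O(1)\ \mbox{ as }k\to\infty .
\end{equation}

\begin{prop}\label{count}
Let $E$ be a finite-dimensional space of test forms of weight $k$, in which only $0$ is trivial. Then $\dim E\le N_k+i_k$.
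\end{prop}

\begin{proof}
Let $\mathcal V$ be the space of $k$-fields $v$ on $Z$ such that $\dbar v=\hat\mu$ for some $\mu\in E$. By Lemma \ref{bounded} and (T1),
$$\dim\mathcal V\ge\dim E-h^1(Z,T^k)+h^0(Z,T^k).$$
For $v\in\mathcal V$, the {\it cocycle}
$$c(v)=p_2^*v-p_1^*v$$
is holomorphic away from the critical points of $p_1$ and $p_2$, since $p_1^*\hat\mu=p_2^*\hat\mu$.

Requiring that $P_w=0$ for all $w\in V$ imposes at most $\sum_w\lceil k(1-1/e(w))\rceil$ linear conditions on $v$. When they hold, $c(v)$ is bounded by Lemma \ref{jet}, and so belongs to $H^0(X,T^k)$. At most $h^0(X,T^k)$ further conditions make $c(v)=0$.

Thus $\mathcal V$ contains a space of invariant fields of dimension at least $\dim E-N_k$. Each of these fields is holomorphic, by the hypothesis on $E$. So $\dim E-N_k\le i_k$.
\end{proof}

\section{Each component has finite type}\label{type}

In this section $k=1$. For Kleinian groups and rational maps, one shows that an invariant vector field vanishes on $\partial\Omega$ by evaluating it at repelling periodic points. The next lemma does without them.

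\begin{lemma}\label{vanishing}
Let $v$ be an invariant vector field on $Z$, with modulus of continuity $O(\delta\log(1/\delta))$. Then $v$ vanishes on $\partial\Omega$ and on $\Omega\setminus\Omega^*$.
\end{lemma}

\begin{proof}
Let $s$ be a marked point. At any $z$ over $s$ with $m(z)\ge2$, equation (\ref{descent}) shows that $v(\omega\zeta)=\omega v(\zeta)$ whenever $\omega^m=1$, so $v(z)=0$. The same equation shows that $v_0$ tends to zero at $s$. Hence $v$ also vanishes at the points over $s$ with $m=1$.

Now let $z_0\in\overline\Omega$ with $v(z_0)\ne0$. We must show that $z_0$ is regular. Choose a coordinate centred at $z_0$ in which $v$ does not vanish on $\overline\D$, and $|v(z')/v(z)-1|\le1/2$ for all $z,z'\in\overline\D$. Near any pair of equivalent points $z_1,z_2\in\D$, an iterate through $(z_1,z_2)$ is given by a convergent Puiseux series $g=b\circ a^{-1}$. Invariance says that each determination of $g$ satisfies
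\begin{equation}\label{ode}
g'(z)=v(g(z))/v(z).
\end{equation}
Let $\Delta$ be the difference of two determinations, from the same iterate or from different ones, which take the same value at $z_1$. Then (\ref{ode}) gives
$$|\Delta'|\le C|\Delta|\log(1/|\Delta|).$$
This is impossible if $\Delta$ has a leading term $c(z-z_1)^\alpha$ with $c\ne0$ and $\alpha>0$, so $\Delta=0$. Thus every such $g$ is single-valued and holomorphic, and two of them which agree at a point are equal.

Suppose that $|z_1|,|z_2|<1/20$. Since $|g'-1|\le1/2$, we can continue $g$ along every segment from $z_1$ to a point of the disc $B=\{|z|<1/2\}$ without its value leaving $\D$. So each pair of equivalent points in $\{|z|<1/20\}$ lies on the graph of a holomorphic map $g:B\to\D$, with $g(z)\sim z$ and $|g'-1|\le1/2$ throughout $B$. If there are finitely many such maps, then $z_0$ is regular.

Otherwise there is a sequence of distinct such maps $g_n$ which converges on $B$ to a non-constant limit. Because $z_0\in\overline\Omega$, we can choose $z\in B\cap\Omega$ with $m(z)=1$. By Hurwitz's theorem, for large $n$ there are points $z_n\to z$ with $g_{n+1}(z_n)=g_n(z)$. Then $z_n\sim z$, so $z_n=z$ for large $n$. Hence $g_n$ and $g_{n+1}$ agree at $z$ and are equal, a contradiction.
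\end{proof}

\begin{prop}\label{orthogonal}
Let $\mu$ be a trivial test form of weight $1$, and let $R$ be a component of $S^*$. Then $\int_R\mu\phi=0$ for every $\phi\in Q(R)$.
\end{prop}

\begin{proof}
Write $\hat\mu=\dbar v$ with $v$ invariant. If $R$ is compact, apply Stokes' theorem to $v_0\phi$. If $R$ is $\C$ or $\C\setminus\{0\}$, then $Q(R)=0$. So we may suppose that $R$ is hyperbolic and not compact.

Let $W$ be a component of $\pi^{-1}(R)$. Its boundary is non-empty and lies in $\partial\Omega\cup(\Omega\setminus\Omega^*)$. Let $\delta$ denote the distance to $\partial W$, with the metric scaled so that $\delta\le1/10$ on $W$. By (T1) and Lemma \ref{vanishing}, $\|v\|\le C\delta\log(1/\delta)$ on $W$. By (T3) we have $\phi=\pi_*\psi$ for some $\psi\in Q(W)$, and then $\int_R\mu\phi=\int_W\hat\mu\psi$.

Let $\theta$ be a Lipschitz function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Following Ahlfors, put $\eta_n=\theta(n^{-1}\log\log(1/\delta))$. These functions are uniformly bounded, have compact support in $W$, tend pointwise to $1$, and satisfy $\|d\eta_n\|\le C/(n\delta\log(1/\delta))$. Hence
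$$\Big|\int_W\eta_n\,\hat\mu\psi\Big|=\Big|\int_W\dbar\eta_n\wedge v\psi\Big|\le\frac{C'}{n}\int_W|\psi|,$$
and the result follows on letting $n\to\infty$.
\end{proof}

\begin{teor}\label{finite_type}
Every component of $S^*$ has finite type. If $\F$ is not elementary, then
$$\sum_R\dim Q(R)\le\#V+3r+r'-\tfrac32\chi(Z),$$
where the sum is over all components $R$ of $S^*$.
\end{teor}

\begin{proof}
Take finitely many components $R_j$ and finite-dimensional subspaces $Q_j\subset Q(R_j)$. Let $E$ consist of the forms $\sum_j\mu_{\phi_j}$ with $\phi_j\in Q_j$, defined as in (\ref{dual_form}). By Proposition \ref{orthogonal} only $0\in E$ is trivial. So $\sum\dim Q_j\le N_1+i_1$ by Proposition \ref{count}, and (T2) gives the first statement.

If $\F$ is not elementary then $\partial\Omega$ is infinite, so $i_1=0$ by Lemma \ref{vanishing}. Now use (\ref{Nk}).
\end{proof}

This bounds the number of moduli of $S$, counting the positions of its marked points. It says nothing about the number of components of $S^*$ which are thrice-punctured spheres.

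\section{Finiteness of the orbit space and the area inequality}\label{area}

{\bf Notation.} By Theorem \ref{finite_type}, each component $S_0$ of $S$ has finitely many marked points, and is obtained from a compact surface $\overline{S_0}$ by removing finitely many {\it punctures}. We give each puncture the weight $\nu=\infty$, and put
$$\chi(S_0,\nu)=\chi(\overline{S_0})-\sum_{s\in\overline{S_0}}\Big(1-\frac1{\nu(s)}\Big).$$
When this number is negative it is at most $-1/42$, and $S_0$ carries a complete hyperbolic metric with cone angles $2\pi/\nu$ and area $-2\pi\chi(S_0,\nu)$.

If $k$ is a multiple of all the finite weights on $S_0$, we write $L_k(S_0)$ for the line bundle on $\overline{S_0}$ whose holomorphic sections are the $k$-fields vanishing to order at least $k(1-1/\nu(s))$ at each $s$. Its degree is $k\chi(S_0,\nu)$.

\subsection{Punctures}

\begin{lemma}\label{half_plane}
Let $D^*\cong\D\setminus\{0\}$ be a neighbourhood of a puncture which contains no marked points. Every component of $\pi^{-1}(D^*)$ is the image of an injective holomorphic map $\beta:\HH\to\Omega$ with $\pi(\beta(u))=\exp(iu)$.
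\end{lemma}

\begin{proof}
Such a component covers $D^*$. If it is not the universal cover, it is the image of an injective holomorphic map $\beta$ on $\D\setminus\{0\}$ with $\pi(\beta(\zeta))=\zeta^m$. An injective map of a punctured disc into a compact Riemann surface extends injectively across the puncture. The point $z_0=\beta(0)$ is not in $\Omega$, since $\pi\circ\beta$ has no limit in $S$ at $0$. So $z_0$ is not equivalent to any other point of $\beta(\D)$. But then the relation on $\beta(\D)$ is $\zeta^m=\zeta'^m$, and $z_0$ is regular after all.
\end{proof}

\begin{lemma}\label{extension}
Let $\hat\mu=\dbar v$, where $\mu$ is a test form and $v$ is an invariant $k$-field. Then $v_0$ extends to a smooth section of $L_k(S_0)$, for every component $S_0$ for which this bundle is defined.
\end{lemma}

\begin{proof}
Since $\dbar v_0=\mu$, the field $v_0$ is smooth on $S^*$, and is holomorphic on a punctured neighbourhood of each marked point and each puncture. At a marked point, apply (\ref{descent}) with $m=\nu$. As $v$ is bounded, $v_0$ vanishes to order at least $k(1-1/\nu)$.

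At a puncture, take $\beta$ from Lemma \ref{half_plane}, with $D^*$ disjoint from the support of $\mu$. We claim that
\begin{equation}\label{koebe}
\|\beta'(u)\|\ge c\,(\im u)^{-3}\qquad\mbox{for }0\le\re u\le2\pi,\ \im u\ge1,
\end{equation}
for some $c>0$. If $\beta$ takes values in a sphere, then its restriction to $\{\im u>1/2\}$ omits an open set, and so is bounded in a suitable M\"obius coordinate. Otherwise we lift $\beta$ to the universal cover $\C$ or $\D$. In each case we have a univalent function on a half-plane, with values in a region where the metric of $Z$ is at least a constant multiple of the Euclidean metric. Koebe's distortion theorem then gives (\ref{koebe}).

The function $f=\beta^*v$ is holomorphic and $2\pi$-periodic on $\HH$, and it is $O((\im u)^{3k})$ by (\ref{koebe}). As a function of $y=\exp(iu)$ it has logarithmic growth at $y=0$, so the singularity is removable. Hence $v_0=(iy)^kf\,\partial_y^{\,k}$ vanishes to order at least $k$.
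\end{proof}

\subsection{Components of non-negative Euler characteristic}

\begin{lemma}\label{negative}
If $\F$ is not elementary, then $\chi(S_0,\nu)<0$ for every component $S_0$ of $S$.
\end{lemma}

\begin{proof}
Suppose that $\chi(S_0,\nu)\ge0$. Then $\overline{S_0}$ is a sphere, or a torus with no marked points or punctures. In either case $L_k(S_0)$, for a suitable $k$, has a non-zero holomorphic section $\sigma$. Let $W$ be a component of $\pi^{-1}(S_0)$, lying in the component $Z_0$ of $Z$. The field $v=\pi^*\sigma$ is holomorphic on $W$, because $m(z)\le\nu(\pi(z))$.

Cover $S_0$ by finitely many sets, each of the form $\{|y|<1/2\}$ in a disc given by Lemma \ref{covering}, or $\{0<|y|<\exp(-1)\}$ in a punctured disc given by Lemma \ref{half_plane}. The pull-back of $v$ by one of the maps $\beta$ in those lemmas is the pull-back of $\sigma$ by $\zeta^m$ or by $\exp(iu)$. Only finitely many functions arise in this way, and we may shrink the discs at the outset so that they are all bounded. Restricting the maps $\beta$ to round discs of a fixed radius, we obtain a constant $C$ and, for each $z\in W$, a holomorphic map $\gamma_z:\D\to W$ with
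$$\gamma_z(0)=z,\qquad\|v(z)\|\le C\|\gamma_z'(0)\|^k.$$

The $\gamma_z$ omit the infinite set $Z_0\setminus W$, so they form a normal family. If $z$ tends to a point $z_\infty\in\partial W$, then any limit of the $\gamma_z$ takes the omitted value $z_\infty$, and is constant by Hurwitz's theorem. Hence $v(z)\to0$. So the extension of $v$ by zero is continuous on $Z_0$, and is holomorphic wherever it does not vanish. By Rad\'o's theorem it is holomorphic on $Z_0$. But it is not identically zero, and it vanishes on the infinite set $Z_0\setminus W$. This is a contradiction.
\end{proof}

\subsection{The finiteness theorem}

\begin{teor}\label{main}
For every holomorphic correspondence $\F$, the orbit space $S$ has finitely many components, and each is a compact Riemann surface with finitely many punctures and finitely many marked points. If $\F$ is not elementary, then every component is a hyperbolic orbifold and
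$$\Area(S)\le2\pi A(\F).$$
In particular $S$ then has at most $42A(\F)$ components.
\end{teor}

\begin{proof}
If $\F$ is elementary, then $\Omega\cap Z_0$ is connected for any component $Z_0$ of $Z$, and it meets every grand orbit in $\Omega$. So $S$ is connected, and Theorem \ref{finite_type} completes the proof.

Suppose that $\F$ is not elementary. Let $S_1,\dots,S_n$ be distinct components of $S$, and write $\chi_j=\chi(S_j,\nu)$. These numbers are negative by Lemma \ref{negative}. Let $k$ be a multiple of all the finite weights on $S_1,\dots,S_n$, and put
$$Q_j=H^0\big(\overline{S_j},\,K\otimes L_k(S_j)^{-1}\big).$$
The elements of $Q_j$ are $(k+1)$-differentials, holomorphic except at the marked points and punctures. By Riemann--Roch, $\dim Q_j\ge-k\chi_j-1$.

Let $E$ consist of the test forms $\mu=\sum_j\mu_{\phi_j}$ with $\phi_j\in Q_j$. Suppose that such a form is trivial. By Lemma \ref{extension}, $v_0\phi_j$ is a smooth $(1,0)$-form on $\overline{S_j}$. Stokes' theorem gives $\int\mu_{\phi_j}\phi_j=0$, so every $\phi_j$ is zero. Thus Proposition \ref{count} applies, and together with Lemma \ref{few_invariant} it gives
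$$\sum_{j=1}^n(-k\chi_j-1)\le N_k+1.$$
Divide by $k$ and let $k\to\infty$. By (\ref{Nk}) we obtain $\sum_j(-\chi_j)\le A(\F)$. Each term is at least $1/42$, so $n\le42A(\F)$. Hence there are finitely many components, and we may take $S_1,\dots,S_n$ to be all of them.
\end{proof}

\begin{cor}\label{no_wandering}
If $\F$ is not elementary, then $\Omega$ has no wandering components: a grand orbit which meets a component of $\Omega$ meets it in infinitely many points.
\end{cor}

\begin{proof}
By Lemma \ref{covering}, a component $W$ of $\Omega$ is a branched cover of a component $S_0$ of $S$. If one fibre is finite, then the degree is finite. In that case $S_0$ has no punctures, by Lemma \ref{half_plane}. So $S_0$ and $W$ are compact, and $W$ is a whole component of $Z$. Then $\F$ is elementary.
\end{proof}

For a rational map, this excludes a wandering Fatou component on which all the iterates are injective, which is the essential case of Sullivan's theorem.

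\begin{cor}
Suppose that a component $W$ of $\Omega$ admits a conformal isomorphism onto $\HH$ which carries $\sim$ to the orbit relation of a Fuchsian group $\Gamma$. Then $\Gamma$ is a lattice, and $\Area(\HH/\Gamma)\le2\pi A(\F)$.
\end{cor}

\begin{proof}
Since $W$ is a disc, $\F$ is not elementary. The surface $\HH/\Gamma$ is a component of $S$, and the order of each of its cone points is at most the weight $\nu$ there. Now apply Theorem \ref{main}.
\end{proof}

\section{Correspondences on the Riemann sphere}\label{sphere}

In this section $Z=\widehat\C$, and $d_i$ is the degree of $p_i$. A component of $X$ of high genus has many critical points, and these make $A(\F)$ large. However, the jets at the critical values are then constrained by the residue theorem on $X$. We show that the constraints are independent when $\F$ satisfies no relations.

\begin{defi}
The {\it graph} of a grand orbit has the points of the orbit as vertices, and an edge from $p_1(x)$ to $p_2(x)$ for each $x\in X$ lying over the orbit. We call $\F$ {\it free} if this graph is a tree for all but countably many grand orbits.
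\end{defi}

Rational maps of degree at least two are free, and so is a free Kleinian group presented by a free basis. For a holomorphic $(k+1)$-differential $\phi$ on $X$, put
$$\nabla\phi=p_{2*}\phi-p_{1*}\phi.$$
This is a meromorphic $(k+1)$-differential on $\widehat\C$, with poles only in $V$.

\begin{lemma}\label{injective}
If $\F$ is free (and $\Omega\ne\emptyset$), then $\nabla$ is injective.
\end{lemma}

\begin{proof}
Let $D$ be a test disc. The graphs of the grand orbits over $D$ are all isomorphic, so they are trees. Their vertices correspond to the inverse branches of $\pi$ on $D$, and their edges to the inverse branches $\gamma$ of $\pi\circ p_1$. The $\gamma$ have disjoint images, so $\sum\|\gamma'\|^2$ is integrable on $D$. Hence $\sum|\gamma^*\phi|$ is finite almost everywhere.

If $\nabla\phi=0$, then at each vertex the sum of $\gamma^*\phi$ over incoming edges equals the sum over outgoing edges. Remove one edge $\gamma_0$, and add these identities over all the vertices on one side of it. By absolute convergence everything cancels except $\gamma_0^*\phi$, which therefore vanishes almost everywhere. Each component of $X$ contains the image of some $\gamma_0$, so $\phi=0$.
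\end{proof}

\begin{teor}\label{free}
If $\F$ is a free non-elementary correspondence on $\widehat\C$, then
$$\Area(S)\le2\pi\Big(\chi(X)-2+\sum_{w\in V}\Big(1-\frac1{e(w)}\Big)\Big).$$
\end{teor}

\begin{proof}
Take $k$ to be a multiple of every $e(w)$, and return to the proof of Proposition \ref{count}. By Lemma \ref{jet}, the cocycle $c(v)$ is meromorphic on $X$, and its principal parts are those of the pull-backs of the jets $P_w$, with the appropriate signs. For $\phi\in H^0(X,K^{k+1})$, the residue theorem applied to the $1$-form $c(v)\phi$ gives
\begin{equation}\label{residue}
\sum_{w\in V}\Res_w(P_w\,\nabla\phi)=0.
\end{equation}

The pole of $\nabla\phi$ at $w$ has order at most $(k+1)(1-1/e(w))$. The order is an integer, so it is at most $k(1-1/e(w))$. The residue pairs such principal parts perfectly with polynomials of degree less than $k(1-1/e(w))$. So (\ref{residue}) is a non-trivial linear condition on $(P_w)_{w\in V}$ unless $\nabla\phi$ is holomorphic. On the sphere that forces $\nabla\phi=0$, and then $\phi=0$ by Lemma \ref{injective}.

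The jets of the fields in $\mathcal V$ therefore lie in a subspace of codimension $h^0(X,K^{k+1})=h^1(X,T^k)$. Consequently Proposition \ref{count} holds with $N_k$ replaced by
$$N_k-h^1(X,T^k)=k\Big(\chi(X)-2+\sum_{w\in V}\Big(1-\frac1{e(w)}\Big)\Big)+O(1).$$
The proof of Theorem \ref{main} now gives the result.
\end{proof}

\begin{cor}\label{bidegree}
Let $\F$ be a non-elementary correspondence on $\widehat\C$, and let $g_j$ be the genera of the components of $X$. Then
$$\Area(S)\le2\pi\Big(d_1+d_2-2+\sum_{g_j\ge2}(2g_j-2)\Big).$$
If $\F$ is free, then $\Area(S)\le2\pi(d_1+d_2-2)$.
\end{cor}

\begin{proof}
The map $p_i$ has $2d_i-\chi(X)$ critical points, counted with multiplicity, and $1-1/e\le(e-1)/2$. Hence $\sum_w(1-1/e(w))\le d_1+d_2-\chi(X)$. Substitute this in Theorems \ref{main} and \ref{free}.
\end{proof}

\section{Conjectured form of the bound}\label{conjectures}

For Kleinian groups, relations among the generators can only lower the area. We expect the same to be true of correspondences.

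\begin{conj}
Every non-elementary correspondence on $\widehat\C$ satisfies $\Area(S)\le2\pi(d_1+d_2-2)$.
\end{conj}

Corollary \ref{bidegree} proves this except when $\F$ is not free and $X$ has a component of genus at least two. In that case $\nabla$ may have a kernel, and our argument gives only the weaker bound. We mention two further questions.

\begin{enumerate}
\item For which correspondences is (\ref{main_ineq}) an equality?
\item Siegel discs, Herman rings and superattracting basins lie outside $\Omega$, because grand orbits are not discrete there. Can a correspondence have infinitely many inequivalent domains of these kinds?
\end{enumerate}

\section{Appendix: Cases of equality}\label{equality}

{\it Schottky groups.} For a Kleinian group with $N$ generators, $X$ is a union of $N$ spheres and $V$ is empty, so $A(\F)=2N-2$. The regular set is the ordinary set. For a Schottky group of rank $N\ge2$, the orbit space is a closed surface of genus $N$, and its area is $2\pi(2N-2)$.

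{\it Rational maps.} Let $f$ be a hyperbolic rational map of degree $d\ge2$. Suppose that its critical points are simple, that none is eventually periodic, and that no two share a grand orbit. Take $X=Z=\widehat\C$, $p_1=\mathrm{id}$ and $p_2=f$, so that $A(\F)=d-1$. Each attracting cycle contributes a torus to $S$, and each of the $2d-2$ critical orbits contributes a marked point of weight $2$. The area is $2\pi(d-1)$.

{\it The modular mating family.} The grand orbits of $\F_a$ are generated by the involution $J_a$ with fixed points $1$ and $a$, and by the covering correspondence of $z^3-3z$ (see \cite{BLNSR}). Take $X=\widehat\C$, and let $Z$ consist of two spheres. Let $p_1$ be the quotient map of $J_a$ onto the first, and let $p_2(z)=z^3-3z$ map onto the second. There are five critical values, with $e=2,2,2,2,3$. So $A(\F)=2/3$, and the orbit space has at most $28$ components for every $a\neq1$.

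Now let $a$ lie in the Klein combination locus, but outside the connectedness locus, and suppose that it is not a critical relation parameter. By \cite{BLNSR}, $S$ contains the modular surface, with one puncture and with cone points of orders $2$ and $3$. The critical value gives a third marked point, of weight $2$. Thus
$$-\chi=-2+1+\tfrac12+\tfrac23+\tfrac12=\tfrac23 .$$
The modular surface alone accounts for $1/6$ of this. The critical value, whose position defines the map $\Psi$ of \cite{BLNSR}, accounts for exactly the remainder.

\begin{thebibliography}{99}

\bibitem{A} L. V. Ahlfors, Finitely generated Kleinian groups, {\it Amer. J. Math.} 86 (1964), 413--429.

\bibitem{As} M. Astorg, The Teichm\"uller space of a rational map immerses into moduli space, {\it Adv. Math.} 313 (2017), 991--1023.

\bibitem{Be} L. Bers, Inequalities for finitely generated Kleinian groups, {\it J. Analyse Math.} 18 (1967), 23--41.

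\bibitem{Bu} S. Bullett, A combination theorem for covering correspondences and an application to mating polynomial maps with Kleinian groups, {\it Conform. Geom. Dyn.} 4 (2000), 75--96.

\bibitem{BL} S. Bullett and L. Lomonaco, Mating quadratic maps with the modular group II, {\it Invent. Math.} 220 (2020), 185--210.

\bibitem{BLNSR} S. Bullett, L. Lomonaco, A. Lobato do Nascimento, P. I. Suarez Navarro and M. Ratis Laude, Tessellating the discreteness locus for the modular mating family of correspondences, arXiv:2608.17243.

\bibitem{BLLM} S. Bullett, L. Lomonaco, M. Lyubich and S. Mukherjee, Mating parabolic rational maps with Hecke groups, arXiv:2407.14780.

\bibitem{BP1} S. Bullett and C. Penrose, Mating quadratic maps with the modular group, {\it Invent. Math.} 115 (1994), 483--511.

\bibitem{BP2} S. Bullett and C. Penrose, Regular and limit sets for holomorphic correspondences, {\it Fund. Math.} 167 (2001), 111--171.

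\bibitem{E} A. L. Epstein, {\it Towers of finite type complex analytic maps}, PhD thesis, City University of New York, 1993.

\bibitem{Fo} O. Forster, {\it Lectures on Riemann Surfaces}, Springer, 1981.

\bibitem{GGS} \'E. Ghys, X. G\'omez-Mont and J. Saludes, Fatou and Julia components of transversely holomorphic foliations, in {\it Essays on Geometry and Related Topics}, Monogr. Enseign. Math. 38 (2001), 287--319.

\bibitem{G} L. Greenberg, On a theorem of Ahlfors and conjugate subgroups of Kleinian groups, {\it Amer. J. Math.} 89 (1967), 56--68.

\bibitem{Kr} I. Kra, {\it Automorphic Forms and Kleinian Groups}, Benjamin, 1972.

\bibitem{LM} L. Lomonaco and S. Mukherjee, Algebraic correspondences and Schwarz reflections: where rational dynamics meets Kleinian groups, arXiv:2511.08408.

\bibitem{LLM} Y. Luo, M. Lyubich and S. Mukherjee, A general dynamical theory of Schwarz reflections, B-involutions, and algebraic correspondences, arXiv:2408.00204.

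\bibitem{MS} C. T. McMullen and D. P. Sullivan, Quasiconformal homeomorphisms and dynamics III: the Teichm\"uller space of a holomorphic dynamical system, {\it Adv. Math.} 135 (1998), 351--395.

\bibitem{S} D. Sullivan, Quasiconformal homeomorphisms and dynamics I: solution of the Fatou--Julia problem on wandering domains, {\it Ann. of Math.} 122 (1985), 401--418.

\end{thebibliography}

\end{document}
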